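\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Stable nonlocal phase transitions]{Rigidity of stable solutions in nonlocal phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $s\in(1/2,1)$ and let $W$ be a double well potential. We prove that every stable solution of
$$\triangle^s u=W'(u)\quad\mbox{in}\quad \R^n,\qquad n\le 7,$$
is one-dimensional. No minimality, flatness or energy bound is assumed. As a consequence, De Giorgi's conjecture holds for these equations in dimension $n\le 8$, with no assumption on the limits at infinity.
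\end{abstract}

\maketitle

\section{Introduction}

This article concerns the conjecture of De Giorgi for the fractional Laplacian in the range $s\in(1/2,1)$. Savin \cite{S2} proved it for energy minimizers, and for monotone solutions that tend to the two pure phases. We prove it, in the same dimensions, for all stable solutions and all monotone solutions.

The equation is
\be\label{eq}
\triangle^s u(x):=PV\int_{\R^n}\frac{u(y)-u(x)}{|y-x|^{n+2s}}\,dy=W'(u(x)),\qquad |u|\le 1,
\ee
and its energy is
$$J(u,\Omega)=\frac14\iint_{\R^{2n}\setminus(\mathcal C\Omega\times\mathcal C\Omega)}\frac{(u(x)-u(y))^2}{|x-y|^{n+2s}}\,dxdy+\int_\Omega W(u)\,dx .$$
We assume that $W$ is smooth, that its critical points in $[-1,1]$ are $-1,0,1$, and that
$$W(\pm1)=0,\qquad W''(\pm1)>0>W''(0).$$
The model case is $W(t)=\frac14(1-t^2)^2$. A solution is \emph{stable} if
$$Q(\varphi):=\frac12\iint\frac{(\varphi(x)-\varphi(y))^2}{|x-y|^{n+2s}}\,dxdy+\int W''(u)\varphi^2\,dx\ge0\qquad\forall\,\varphi\in C_c^\infty(\R^n).$$
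There is a unique increasing function $g$ with $g(0)=0$ and $g(\pm\infty)=\pm1$ such that $g(x_n)$ solves \eqref{eq}, see \cite{CS}, \cite{PSV}. We call $u$ \emph{one-dimensional} if $u\equiv\pm1$, or if $u=g(e\cdot x-c)$ with $|e|=1$.

Our main result is the classification of stable solutions.

\begin{thm}\label{TM}
Let $s\in(\frac12,1)$ and $n\le7$. Every stable solution of \eqref{eq} in $\R^n$ is one-dimensional.
\end{thm}

It gives the conjecture in its original form.

\begin{thm}\label{T8}
Let $s\in(\frac12,1)$ and $n\le8$. Every solution of \eqref{eq} in $\R^n$ with $\p_nu>0$ is one-dimensional.
\end{thm}

The main theorem of \cite{S2} states, in any dimension, that a global minimizer with asymptotically flat zero set is one-dimensional. By the convergence of the energies of minimizers \cite{SV1}, such a minimizer satisfies the hypothesis of the next theorem, which we obtain along the way.

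\begin{thm}\label{T1}
Let $s\in(\frac12,1)$, $n\ge 2$, and let $u$ be a stable solution of \eqref{eq} in $\R^n$ with
$$\liminf_{R\to\infty}\frac{J(u,B_R)}{J(g(x_n),B_R)}\le1 .$$
Then $u$ is one-dimensional.
\end{thm}

To our knowledge, Theorem \ref{TM} was known only for $n\le2$, by Sire and Valdinoci \cite{SiV} and Cabr\'e and Sire \cite{CS}, and Theorem \ref{T8} only for $n\le3$, by Cabr\'e and Cinti \cite{CC}. For $s=\frac12$, Figalli and Serra \cite{FS} classified the stable solutions in $\R^3$. For $s<\frac12$ see \cite{DSV}, \cite{CCS}. We do not treat $s\le\frac12$. The dimensions $7$ and $8$ are expected to be optimal, and a monotone counterexample for $n\ge9$ is announced in \cite{CLW}, but we do not address this question.

For the classical Laplacian the corresponding results are very recent. After Savin's work \cite{S1} on minimizers, stable solutions were classified in $\R^3$ in \cite{CFFFS} and \cite{L1}, and for $n\le7$ under an energy bound in \cite{L2}. The OpenAI preprint \cite{O} treats $n\le7$ without an energy bound. We use no theorem from these four papers, but we take from \cite{O} the plan of combining the reach of the zero set, a fourth moment of its curvature and a radial test function.

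The reach $\rho$ at a point of $\{u=0\}$ is the radius of the largest pair of tangent balls that miss $\{u=0\}$. Two layers at distance $2\rho$ attract each other with a force of order $\rho^{-2s}$; see \cite{CLW}, \cite{CDSV} for interactions of this kind, and \cite{WW} for the local case. We prove a differential inequality for $\log\rho$ by the two-point method of Andrews \cite{A} and Brendle \cite{B}, and a stability inequality on $\{u=0\}$. Both contain the attraction with an explicit constant. Together they show that the irregular part of $\{u=0\}$ is negligible, and that on average $\rho$ grows at least like $|x|^{2/(1+2s)}$. This polynomial growth is due to the nonlocal interaction, and in dimension $7$ it contradicts the same two inequalities.

Section 2 collects some preliminary facts. In Section 3 we estimate the mean curvature of an isolated layer. In Section 4 we prove Theorem \ref{T1} and show that the reach controls the regularity of $\{u=0\}$. The two inequalities are derived in Sections 5 and 6. Theorems \ref{TM} and \ref{T8} are proved in Section 7.

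\section{Notation and preliminaries}

Let $n\ge2$. We write $x=(x',x_n)$, we denote balls of $\R^{n-1}$ by $B_R'$, and we set
$$p:=2s\in(1,2),\qquad m:=n-1,\qquad\alpha:=\tfrac{p-1}2,\qquad K(z):=|z|^{-n-p}.$$
In double integrals $K$ means $K(x-y)$. The function $\chi_R=\chi_1(\cdot/R)$ is a smooth radial cutoff, equal to $1$ in $B_R$ and to $0$ outside $B_{2R}$. We recall from \cite{CS}, \cite{PSV} that $g'(t)$ is comparable to $(1+|t|)^{-1-p}$, and we define
$$\gamma(t):=\frac12\int z_1^2\,g'(t+z_n)K(z)\,dz\le C(1+|t|)^{1-p},\qquad\sigma:=\int_\R\gamma g'\,dt .$$
We fix $c_0>0$ such that $W''\ge c>0$ when $1-c_0\le|t|\le1$.

Until the proof of Theorem \ref{T8}, a \emph{solution} is a stable solution of \eqref{eq} in $\R^n$. Solutions have universally bounded derivatives of each order, and they form a compact family in $C^\infty_{loc}$. The only constant ones are $\pm1$. We pass to subsequences without comment, and $R_0$ denotes a large universal constant. Let
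$$\Sigma:=\{u=0\},\qquad M:=\Sigma\cap\{|\nabla u|>g'(0)/2\}.$$
On the smooth hypersurface $M$ we write $\nu=\nabla u/|\nabla u|$, $A=-D\nu$ and $H=\tr A$. Tangential components are denoted by $(\cdot)^T$.

\begin{lem}\label{decay}
$1-|u|+|\nabla u|\le C(1+\dist(\cdot,\Sigma))^{-p}$.
\end{lem}

\begin{proof}
A solution $u\ge0$ is identically $1$. Indeed, a limit of translates of $u$ attains the value $\inf u$, and $W'\ge0$ at this value. If $\inf u<1$, the limit therefore vanishes identically, and it is not stable. The case $u\le0$ is similar. By compactness, $|u|\ge1-c_0$ at distance $\ge C$ from $\Sigma$.

If $u\ge1-c_0$ in $B_{2t}$, then $\triangle^s(1-u)\ge c(1-u)$ there, and comparison gives $1-u\le2(1-\chi_t)+Ct^{-p}$. Interior estimates give the gradient bound.
\end{proof}

We use two results of Savin which do not require minimality.

\begin{lem}\label{savin}
a) Suppose that a ball of radius $R\ge R_0$ is disjoint from $\Sigma$ and has $y\in\Sigma$ on its boundary. Then $y\in M$ and $|A(y)|\le C/R$. Moreover $u(y+z)-g(\nu(y)\cdot z)\to0$ in $C^\infty_{loc}$ as $R\to\infty$.

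b) Let $\Sigma_j$ be zero sets of solutions, $R_j\to\infty$, and $\Sigma_j/R_j\to\Sigma_\infty$ locally in the Hausdorff sense. Let $\varphi$ be smooth near $y\in\Sigma_\infty$, with $\varphi\ge0$ on $\Sigma_\infty$, $\varphi(y)=0$ and $\nabla\varphi(y)\ne0$. Then the trace of $D^2\varphi(y)$ on $\nabla\varphi(y)^\perp$ is nonnegative.
\end{lem}

Part a) is \cite[Lemma 4.5, Remark 4.4]{S2}, and part b) is the viscosity property \cite[Proposition 4.7]{S2}. Indeed, if b) failed, then $\Sigma_j$ would be touched from below, in a ball of size $cR_j$, by a quadratic graph with curvatures $O(1/R_j)$ and mean curvature $\ge c/R_j$. That proposition, with $R$ a large multiple of $R_j$, excludes this.

Let $\mu$ be the sum of the area measure of $M$ and the counting measure of a maximal $1$-separated subset of $\Sigma\setminus M$. Then $c\le\mu(B_2(x))\le C$ for $x\in\Sigma$.

\begin{lem}\label{vol}
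If $0\in\Sigma$ and $2\le t\le R$, then $cR^m\le\mu(B_R)\le CR^n$ and
$$\int_{B_R}|\nabla u|\le C\mu(B_{3R}),\qquad\int_{B_R\cap\{\dist(\cdot,\Sigma)\ge t\}}\dist(\cdot,\Sigma)^{-p}\le Ct^{1-p}\mu(B_{3R}).$$
\end{lem}

\begin{proof}
A point at distance $\tau\ge R_0$ from $\Sigma$ has the form $y\pm\tau\nu(y)$, with $y\in M$ and $\tau|A(y)|\le C$. The area formula gives $|B_R\cap\{\dist(\cdot,\Sigma)\le t\}|\le Ct\,\mu(B_{3R})$. Taking $t=R$ gives the lower bound for $\mu$. Dyadic summation and Lemma \ref{decay} give the two integral bounds.
\end{proof}

We use stability in the form of Sternberg and Zumbrun \cite{SZ}. Let
$$\mathcal D(x,y):=|\nabla u(x)||\nabla u(y)|-\nabla u(x)\cdot\nabla u(y)\ge0 .$$
For every bounded Lipschitz $\zeta\ge0$ in $H^1(\R^n)$ we have
\be\label{SZ}
\iint\Big[\zeta(x)^2\mathcal D(x,y)-(\zeta(x)-\zeta(y))_+^2|\nabla u(x)||\nabla u(y)|\Big]K\le0 .
\ee
To see this, note that $0\le Q(\zeta|\nabla u|)=\sum_iQ(\zeta u_i)-\iint\zeta(x)\zeta(y)\mathcal DK$. The linearized equation gives $\sum_iQ(\zeta u_i)=\frac12\iint(\zeta(x)-\zeta(y))^2\nabla u(x)\cdot\nabla u(y)K$, and \eqref{SZ} follows by symmetry in $x,y$.

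\begin{defn}
The \emph{regularity scale} $\ell(x)$ of $x\in\Sigma$ is the supremum of the radii $R$ with the following property, or $0$ if there are none. In orthonormal coordinates $z$ centered at $x$ we have $\sgn u=\sgn(z_n-f(z'))$ in $B_R$, where $f(0)=0$, $\nabla f(0)=0$ and
$$R\|D^2f\|_{L^\infty(B_R')}+R^{1+\alpha}[D^2f]_{C^\alpha(B_R')}\le1/100 .$$
\end{defn}

\begin{lem}\label{defect}
Let $\mathcal Q(x,t):=\iint_{B_t(x)\times B_t(x)}\mathcal DK$.

a) If $u_j(0)=0$, $t_j\to\infty$ and $\mathcal Q_j(0,t_j)\to0$, then $u_j\to g(e\cdot x)$ for some unit vector $e$.

b) If $0\in\Sigma$ and $R_0\le t\le R$, then $\{x\in\Sigma\cap B_{2R}:\ell(x)\le t\}$ is covered by $Ct^NR^{-p}\mu(B_{CR})$ unit balls, with $N$ universal. In particular $\mu(B_R\setminus M)\le CR^{m+1-p}$.
\end{lem}

\begin{proof}
a) In the limit $\mathcal D\equiv0$, so the limit is a monotone function of one variable. It vanishes at $0$, and its limits at infinity are stable constants.

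b) Suppose that $\mathcal Q(x,5t)\le t^{-N_1}$. By a), near $\Sigma\cap B_{4t}(x)$ we have $|\nabla u|\ge c$, and the direction of $\nabla u$ is Lipschitz. Hence $|\nu(y)-\nu(x)|^{2n+2}\le Ct^{n+p-N_1}$ on $\Sigma\cap B_{4t}(x)$. In particular, a line parallel to $\nu(x)$ meets this set at most once. Thus in $B_{2t}(x)$ the set $\Sigma$ is a single graph with bounded derivatives, and its slope is a large negative power of $t$ if $N_1$ is large. Interpolation gives $\ell(x)>t$.

On the other hand, \eqref{SZ} with $\zeta=\chi_{7R}$ and Lemma \ref{vol} give $\mathcal Q(0,7R)\le CR^{-p}\mu(B_{CR})$. The covering bound follows.
\end{proof}

\section{Estimates for a single layer}

In this section we show that the mean curvature of a layer which is isolated at scale $R$ is $O(R^{-p})$, and we compute its leading term. Let $\mathcal L:=\triangle^s-W''(g(x_n))$. We begin with the known nondegeneracy of $g$, and include the short proof.

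\begin{lem}\label{nondeg}
Every bounded solution of $\mathcal L\omega=0$ in $\R^n$ is a multiple of $g'(x_n)$.
\end{lem}

\begin{proof}
Outside a horizontal slab we have $W''(g)\ge c$. So if $\lambda$ is the supremum of $\omega/g'$ in the slab, then $\omega\le\lambda g'$ everywhere. If the supremum is attained, then $\omega=\lambda g'$ by the strong maximum principle.

Apply this to a horizontal increment of $\omega$. In a limit of horizontal translates the supremum is attained, so a bounded function has increment $\lambda g'$, and $\lambda=0$. The same holds for $-\omega$. Thus $\omega$ depends only on $x_n$, and the supremum for $\omega$ itself is attained.
\end{proof}

\begin{prop}\label{layer}
Let $0\in\Sigma$ and $\ell(0)>R\ge R_0$, with $\nu(0)=e_n$. Let $d$ be the signed distance to $\Sigma$, and $w:=u-g(d)$. Then in $B_{R/2}$
\be\label{L1}
|w|+|\nabla w|\le CR^{-p},\qquad|H|+|\nabla H|\le CR^{-p},
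\ee
and in $B'_{R/4}$
\be\label{L2}
|D^2f(x')-D^2f(y')|\le CR^{-p}|x'-y'|^{3\alpha/2}+CR^{-2}|x'-y'| .
\ee
Suppose that, along a sequence of solutions, $R\to\infty$, $R\|D^2f\|_{L^\infty(B_R')}\to0$ and $u(R\,\cdot)\to u_\infty$ weakly-$*$. Then
\be\label{L3}
\sigma R^pH(0)\to2\int(u_\infty-\sgn z_n)K(z)\,dz .
\ee
\end{prop}

\begin{proof}
Let $\mathcal N(x):=|w(x)|+|\nabla w(x)|+\sup_{\Sigma\cap B_1(x)}(|H|+|\nabla H|)$. By Lemmas \ref{decay} and \ref{savin}, $\mathcal N\to0$ uniformly in $B_{3R/4}$ as $R\to\infty$.

\smallskip
{\it Step 1: an expansion.} Consider a sequence of solutions, in coordinates centered at a point of the layer with normal $e_n$. Assume that $\mathcal N\le C\lambda$ in $B_{4\varrho}$, where $\varrho\le R/10$, $\varrho\to\infty$, $\lambda\to0$ and $\lambda\ge c\varrho^{-p}$. Let $f$ be the graph function in these coordinates, $q$ its quadratic Taylor polynomial at $0$, and $\tau:=\varrho\|D^2f\|_{L^\infty(B'_{2\varrho})}\le C$.

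We view the mean curvature equation in $B'_{2\varrho}$ as a linear equation $a_{ij}f_{ij}=H$. We split $f$ into a solution of the homogeneous equation and a solution with zero boundary values. Schauder estimates give, in $B'_\varrho$,
\be\label{sch}
|D^2f(x')-D^2f(y')|\le C\lambda|x'-y'|^\alpha+C\tau\varrho^{-2}|x'-y'| .
\ee
The same argument derives \eqref{L2} from \eqref{L1}.

Write $g=g(x_n)$, and define $\omega:=u-g+qg'$ in $\R^n$. Since $\mathcal Lg'=0$,
\be\label{om}
\mathcal L\omega=H(0)\gamma(x_n)+\big[W'(u)-W'(g)-W''(g)(u-g)\big].
\ee
In $B_\varrho$ we have $\omega=w+E_1+E_2+\p_nE_3$, where
$$E_1=(q-f)g',\qquad E_2=g(d)-g(x_n-f),\qquad E_3=f^2\int_0^1(1-t)g'(x_n-tf)\,dt .$$
These terms are controlled by $|f|+|q|\le C\tau\varrho^{-1}|x'|^2$ and
\be\label{E}
\begin{gathered}
|q-f|\le C\lambda|x'|^{2+\alpha}+C\tau\varrho^{-2}|x'|^3,\\
|E_2|\le C\varrho^{-2}|x'|^2(1+|x_n-f|)^{-p}.
\end{gathered}
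\ee
We integrate these bounds against the kernel, after integrating $\p_nE_3$ by parts. For fixed $S\ge1$ we obtain, in $B_{S/2}$,
\begin{align*}
\triangle^s[(1-\chi_S)\omega]&=I_\varrho+O(\lambda S^{-\alpha}+\tau\varrho^{-p})+o(\varrho^{-p}),\\
I_\varrho&:=\int(1-\chi_{\varrho/2})(u-\sgn z_n)K(z)\,dz=O(\varrho^{-p}).
\end{align*}
In the same way, all derivatives of the left side are $O(\lambda)$.

\smallskip
{\it Step 2: the limit.} Assume also that $\tau\varrho^{-p}=o(\lambda)$. Locally $\omega=O(\lambda)$. The bracket in \eqref{om} is a smooth multiple of $(u-g)^2=(u-g-qg')\omega+(qg')^2$. Interior estimates now give $\omega/\lambda\to\bar\omega$ in $C^\infty_{loc}$, and
$$\mathcal L\bar\omega=\bar H\gamma-\bar I,\qquad\bar H:=\lim H(0)/\lambda,\qquad\bar I:=\lim I_\varrho/\lambda .$$
By the implicit function theorem, $(f-q)/\lambda\to h$ in $C^\infty_{loc}$. Here $h$ vanishes to second order at $0$, and $[D^2h]_{C^\alpha(\R^m)}\le C$ by \eqref{sch}. Also $w/\lambda\to\bar w=\bar\omega+hg'$ in $C^1_{loc}$, where $\bar w$ is bounded and vanishes on $\{x_n=0\}$.

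The third order horizontal increments of $\bar\omega$ are bounded, so by Lemma \ref{nondeg} they are multiples of $g'$. Restricting to $\{x_n=0\}$, we see that those of $h$ are constant, and then that those of $\bar w$ vanish. Hence $h=0$, and $\bar\omega=\bar w$ depends only on $x_n$. Testing the equation with $g'$ gives
\be\label{HI}
\sigma\bar H=2\bar I .
\ee
If $\bar I=0$, then $\bar H=0$ and, by Lemma \ref{nondeg}, $\bar\omega=0$. In this case $\mathcal N/\lambda\to0$ locally uniformly.

\smallskip
{\it Step 3: conclusion.} Suppose that $\sup_{B_{3R/4}}(\frac34R-|x|)^p\mathcal N(x)\to\infty$ along a sequence. Let $\bar x$ realize half of the supremum, and put $\lambda=\mathcal N(\bar x)$ and $\varrho=(\frac34R-|\bar x|)/10$. Then $\lambda\varrho^p\to\infty$, so $|d(\bar x)|=o(\varrho)$ by Lemma \ref{decay}. If $d(\bar x)$ is bounded, then Step 2, applied at the projection of $\bar x$ on $\Sigma$, gives a contradiction.

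Suppose that $|d(\bar x)|\to\infty$. Given a point at bounded distance from $\bar x$, apply Step 1 at its projection, so that the point becomes $te_n$. There \eqref{om} reads $\triangle^s\omega=H(0)\gamma(t)+W'(u)-W'(g(d))$. By \eqref{E},
$$|\triangle^s(\omega-\chi w)(te_n)|\le C\lambda\int_\R g'(y_n)|t-y_n|^{-\alpha}dy_n+C\varrho^{-p}=o(\lambda),$$
where $\chi$ is the cutoff $\chi_{\varrho/4}$ centered at $\bar x$. Thus $\chi w/\lambda$, centered at $\bar x$, converges in $C^1_{loc}$ to a bounded solution of $\triangle^s\bar w=W''(\pm1)\bar w$. This solution is zero, which is again a contradiction.

This proves \eqref{L1}. Finally, \eqref{L3} is \eqref{HI} with $\lambda=R^{-p}$ and $\varrho=R/10$.
\end{proof}

\section{Multiplicity one}

In this section we show that $\Sigma$ is almost stationary for the area at large scales, and we deduce a regularity theorem of Allard type. For the classical Laplacian such a theorem is due to Wang \cite{W}.

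\begin{lem}[First variation]\label{fv}
There is a universal $\delta_0\in(0,1)$ with the following property. If $0\in\Sigma$, $R\ge R_0$, and $X$ is a vector field supported in $B_R$ with $|DX|+R|D^2X|\le1$, then
$$\Big|\int_M\dv_\Sigma X\Big|\le CR^{-\delta_0}\mu(B_{CR}).$$
\end{lem}

\begin{proof}
Multiplying the equation by $X\cdot\nabla u$ gives
\begin{multline*}
\frac14\iint(u(x)-u(y))^2\Big[\dv X(x)+\dv X(y)-(n+p)\frac{(x-y)\cdot(X(x)-X(y))}{|x-y|^2}\Big]K\\+\int W(u)\dv X=0 .
\end{multline*}
Freezing $DX$ at $x$ changes the bracket by $O(\min\{1,|x-y|/R\})$, and only when $x$ or $y$ is in $B_R$. For $|z|\le R$ we have $\int_{B_{2R}}(u(x+z)-u(x))^2dx\le2|z|\int_{B_{3R}}|\nabla u|$. By Lemma \ref{vol}, it follows that $|\int T:DX|\le CR^{1-p}\mu(B_{CR})$, where
$$T(x):=W(u)I+\frac14\int(u(x+z)-u(x))^2\Big(2I-(n+p)\frac{z\otimes z}{|z|^2}\Big)K(z)\,dz .$$
By Lemma \ref{decay}, $|T|\le C(1+\dist(\cdot,\Sigma))^{-p}$.

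Let $t$ be a small power of $R$. The points at distance more than $t$ from $\Sigma$ contribute $O(t^{1-p})\mu(B_{CR})$ to $\int T:DX$. Among the others, those whose projection has $\ell\le t^6$ contribute $O(t^{6N+n}R^{-p})\mu(B_{CR})$, by Lemma \ref{defect}. If $\ell(y)>t^6$, then by \eqref{L1} the function $u(y+z)-g(\nu(y)\cdot z)$ is $O(t^{-2})$ in $C^1(B_{2t^2})$. So the integral of $T$ over the normal segment of length $2t$ centered at $y$ is $T_0+O(t^{1-p})$. Here $T_0$ is the integral over the whole normal line for the one-dimensional solution. Hence
$$\Big|\int_MT_0:DX\Big|\le CR^{-\delta_0}\mu(B_{CR}).$$
By symmetry $T_0=\sigma_0(I-\nu\otimes\nu)+\sigma_1\nu\otimes\nu$. The last estimate, for $u=g(x_n)$ and $X=x_n\chi_{R/2}e_n$, shows that $\sigma_1=0$. Since $\tr T>0$, we have $\sigma_0>0$.
\end{proof}

For $x\in\Sigma$ let
$$\Theta(x,t):=c_mt^{-m}\int_M\Big(1-\frac{|y-x|^2}{t^2}\Big)_+^4d\mu(y),$$
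with $c_m$ chosen so that $\Theta=1$ for a hyperplane. By Lemmas \ref{vol} and \ref{defect}, $\mu(B_t(x))\le Ct^m\Theta(x,2t)$ for $t\ge R_0$. For such $t$, Lemma \ref{fv} with a radial field gives
\be\label{mono}
t\p_t\Theta=\frac{8c_m}{t^{m+2}}\int_M\Big(1-\frac{|y-x|^2}{t^2}\Big)_+^3((y-x)\cdot\nu(y))^2+O\big(t^{-\delta_0}\Theta(x,Ct)\big).
\ee
Integrating downwards in $t$, we find that
\be\label{down}
\Theta(x,\cdot)\le2\ \mbox{ on }[R,CR]\quad\Longrightarrow\quad\Theta(x,t)\le\Theta(x,R)+Ct^{-\delta_0}\ \mbox{ for }1\le t\le R .
\ee

\begin{lem}\label{one}
If $\Theta(x,t)\le1+Ct^{-\delta_0}$ for all $x\in\Sigma$ and $t\ge1$, then $u$ is one-dimensional.
\end{lem}

\begin{proof}
We may assume that $\Sigma\ne\emptyset$. Fix $x_0\in\Sigma$, a large $t$, and a small power $\tau$ of $t$. By Lemma \ref{defect}, all $x\in\Sigma\cap B_{2t}(x_0)$ outside a set of measure $Ct^{m-1}$ satisfy $\ell(x)>\tau^2$, and hence $\Theta(x,\tau)\ge1-C/\tau$. For these $x$, integrating \eqref{mono} from $\tau$ to $10t$ gives
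$$\int_{M\cap B_{2t}(x_0)}((y-x)\cdot\nu(y))^2d\mu(y)\le C\tau^{-\delta_0}t^{m+2}.$$
By Fubini's theorem, for some $y$ the integral in $x$ over $\Sigma\cap B_{2t}(x_0)$ obeys the same bound. The lower bound for $\mu$ then shows that $\Sigma\cap B_t(x_0)$ lies within $Ct^{1-\delta_1}$ of a hyperplane, for some $\delta_1>0$.

The hyperplanes for $t$ and $2t$ form an angle $O(t^{-\delta_1})$. Otherwise $\Sigma\cap B_t(x_0)$ would be covered by $o(t^{m\delta_1})$ balls of radius $t^{1-\delta_1}$, and its measure would be $o(t^m)$. So the normals converge, to a limit which does not depend on $x_0$. After a rotation,
$$|x_n-y_n|\le C(1+|x-y|)^{1-\delta_1}\qquad\mbox{for all }x,y\in\Sigma .$$
Since $\ell$ is unbounded, $u$ has opposite signs far above and far below $\Sigma$, say positive above. Thus, for each unit vector $e$ with $e\cdot e_n>0$,
\be\label{lim}
u(x\pm te)\to\pm1\quad\mbox{as }t\to\infty,\mbox{ uniformly when }\dist(x,\Sigma)\mbox{ is bounded}.
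\ee

We conclude by sliding, as in \cite{BHM}. Let $u^t:=u(\cdot+te)$. If $\inf(u^t-u)<0$, then the maximum principle, applied to a limit of translates, gives a point where
\be\label{sl}
u^t<u,\qquad u>-1+c_0,\qquad u^t<1-c_0 .
\ee
By \eqref{lim} and Lemma \ref{decay}, this is impossible for large $t$. Let $t_*\ge0$ be the least number such that $u^t\ge u$ for all $t\ge t_*$. If $t_*>0$, then \eqref{sl} holds for some $t_j\uparrow t_*$ at points $x_j$, and these stay at bounded distance from $\Sigma$. By the strong maximum principle, the limit of $u(x_j+\cdot)$ has period $t_*e$. This contradicts \eqref{lim}. Hence $\p_eu\ge0$ whenever $e\cdot e_n>0$, and $u$ is one-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $R_j$ realize the lower limit. The potential energy gives $\mu(B_{R_j-1})\le CR_j^m$. By Lemma \ref{fv}, $M/R_j$ converges to a stationary varifold in $B_1$. By Lemma \ref{defect}, $\ell\to\infty$ outside a set of measure $o(R_j^m)$. Integrating the energy density $W(u)+\frac14\int(u(x)-u(y))^2K\,dy$ along normal segments, we see that the mass of the varifold is at most $|B_1'|$. Its monotonicity formula gives $\limsup_j\Theta(x,\lambda R_j)\le1$ for each $x\in\Sigma$, locally uniformly in $\lambda\in(0,1)$. Now apply \eqref{down} and Lemma \ref{one}.
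\end{proof}

\begin{prop}\label{balls}
Suppose that $0\in\Sigma$, $R\ge R_0$, and both balls $B_R(\pm Re_n)$ are disjoint from $\Sigma$. Then $\ell(0)\ge cR$.
\end{prop}

\begin{proof}
On $\Sigma$ we have $|y_n|\le|y|^2/(2R)$.

\smallskip
{\it Step 1: doubling.} We claim that for each $\Lambda>1$
\be\label{dbl}
\mu(B_{\Lambda t})\le C_\Lambda\mu(B_t)\qquad\mbox{if }C_\Lambda\le t\le R/C_\Lambda;
\ee
compare \cite{CM}. Rescale so that $t=1$, and let $\varphi=4\Lambda^2-|y'|^2+4my_n^2$. Then
$$\dv_\Sigma\nabla\varphi_+^j=j\varphi_+^{j-2}\Big[(j-1)|(\nabla\varphi)^T|^2+\varphi\big((8m+2)|\nu'|^2-2m\big)\Big].$$
On $M\cap(B_{4\Lambda}\setminus B_1)$ the height $y_n$ is small, so either $|\nu'|\ge\frac12$ or $|(\nabla\varphi)^T|\ge1$. For large $j$ the divergence is therefore nonnegative there, and at least $c_\Lambda$ in $B_\Lambda\setminus B_1$. We may cut off the field in $B_{4\Lambda}\setminus B_{3\Lambda}$, where it vanishes near $\Sigma$. Lemma \ref{fv} gives
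$$\mu(B_{\Lambda t})\le C_\Lambda\mu(B_t)+C_\Lambda t^{-\delta_0}\mu(B_{C\Lambda t}).$$
We iterate this $\lceil1/\delta_0\rceil$ times and use Lemma \ref{vol} to obtain \eqref{dbl}.

\smallskip
{\it Step 2: the density stays close to $1$.} Lemma \ref{fv} with $X=y_n\chi_t^2e_n$ gives $\int_{M\cap B_t}|\nu'|^2\le C(t^2R^{-2}+t^{-\delta_0})\mu(B_{Ct})$. With \eqref{mono} and \eqref{dbl}, this yields
$$t\p_t\log\Theta(0,t)\le C(t^2R^{-2}+t^{-\delta_0})\qquad\mbox{for }C\le t\le R/C .$$
For fixed $t$, Lemma \ref{savin} gives $\Theta(0,t)\to1$ as $R\to\infty$. Hence $\Theta(0,t)\le1+o(1)$ whenever $1\ll t\ll R$.

\smallskip
{\it Step 3: blow-up.} Suppose that $(1+\ell(0))/R\to0$ along a sequence, and choose $R'$ with $1+\ell(0)\ll R'\ll R$. At the scales $R'\ll t\ll R$, the bound of Step 2 holds for all centers in $B_{R'}$. By \eqref{down},
$$\Theta(x,t)\le1+o(1)+Ct^{-\delta_0}\qquad\mbox{for }x\in\Sigma\cap B_{R'},\quad1\le t\le R' .$$
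The usual point selection gives $x\in\Sigma\cap B_{R'/2}$ and $\Lambda\to\infty$ such that $\lambda:=1+\ell(x)\le1+\ell(0)$, and $1+\ell\ge\lambda/2$ on $\Sigma\cap B_{\Lambda\lambda}(x)$.

If $\lambda$ is bounded, then the limit of $u(x+\cdot)$ is one-dimensional by Lemma \ref{one}, since the area of $M$ is lower semicontinuous. If $\lambda\to\infty$, then by Proposition \ref{layer} the sets $(\Sigma-x)/\lambda$ converge in $C^{2,\alpha}_{loc}$, with multiplicity one, to a properly embedded minimal hypersurface. It has $\Theta\le1$, so it is a hyperplane. In both cases $\ell(x)/\lambda\to\infty$, which is a contradiction.
\end{proof}

\section{The reach of $\{u=0\}$}

Adding variables preserves stability and only multiplies $W$ by a constant. So it suffices to prove Theorem \ref{TM} for $n=7$. From now on $n=7$, $m=6$, and $u$ is a fixed solution which is \emph{not} one-dimensional, with $0\in\Sigma$. Constants may depend on $u$.

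For $x\in M$ and $y\in\Sigma\setminus\{x\}$ let
$$k_\pm(x,y):=\pm\frac{2\nu(x)\cdot(y-x)}{|y-x|^2},\qquad\frac1{\rho_0(x)}:=\sup_y|k_\pm(x,y)| .$$
Set $\rho_0=0$ on $\Sigma\setminus M$. The function $\rho_0$ is the reach. By Proposition \ref{balls}, $1+\rho_0$ is comparable to $1+\ell$. It is finite, since otherwise $u$ would be one-dimensional by \eqref{L1}. It follows that $\rho_0(x)\le C(1+|x|)$.

We control $\Sigma$ only in $C^{2,\alpha}$ at the scale $\rho_0$, so we regularize the reach, using two small parameters $\eps,\delta$. Let $\varpi$ be smooth and nondecreasing, with $\varpi=0$ on $(-\infty,1]$ and $\varpi=1$ on $[2,\infty)$. Define
$$\kappa_\pm:=\sup_y\,k_\pm\,\varpi\big(k_\pm|y-x|/\delta\big),\qquad\rho_\pm:=1/\kappa_\pm,\qquad v_\pm:=\log\kappa_\pm .$$
When $\delta=0$ the factor $\varpi$ is omitted. Let
$$v:=\begin{cases}\max\{v_+,v_-\}&\mbox{if }|v_+-v_-|\ge\eps,\\[2pt]\frac12(v_++v_-)+\frac1{4\eps}\big((v_+-v_-)^2+\eps^2\big)&\mbox{otherwise,}\end{cases}$$
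and
$$P:=I-e^{-v}\sqrt{A^2}.$$
Put $\theta_\pm:=\p v/\p v_\pm\ge0$, so that $\theta_++\theta_-=1$. Let $D:=|\nabla v_+-\nabla v_-|$ on $\{|v_+-v_-|<\eps\}$, and $D:=0$ elsewhere. On this set $\nabla\theta_+=(\nabla v_+-\nabla v_-)/(2\eps)$. Where $\theta_\pm>0$ we have
$$v-2\eps\le v_\pm\le v,\qquad|\nabla v_\pm-\nabla v|\le D .$$
Gradients of functions on $\Sigma$ are tangential. The constants $c,C$ do not depend on $\eps$ or $\delta$.

\begin{lem}\label{twopoint}
Given small $\eps,h>0$, there are $\delta>0$ small and $L_0$ large such that the following holds whenever $\rho_0(x_0)\ge L_0/4$.

a) At $x_0$ we have $\frac12\le\rho_0e^v\le2$. In $B_{c\rho_0(x_0)}(x_0)$ we have $|\nabla v|+D\le C/\rho_0$.

b) For every Lipschitz $\phi\ge0$ supported in that ball,
$$\int_\Sigma\nabla v\cdot\nabla\phi+\big(|P\nabla v|^2-|A|^2-C\eps|\nabla v|^2\big)\phi\le h\,\rho_0(x_0)^{m-1}\|\nabla\phi\|_\infty .$$
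\end{lem}

\begin{proof}
Consider a sequence of points with $\rho_0\to\infty$, and rescale $\Sigma$ by $\rho_0$ around them. We obtain a closed set $\Sigma_\infty$ which satisfies Lemma \ref{savin} b). By Propositions \ref{balls} and \ref{layer}, $\Gamma:=\Sigma_\infty\cap B_c$ is a minimal graph with universal bounds on its derivatives, and the convergence is $C^2$ in $B_c$. We first study the functions $v$ associated with $\Sigma_\infty$, in a smaller ball.

\smallskip
{\it Step 1: dependence on $\delta$.} When $x$ varies, we keep $y$ fixed if it is far from $x$, and otherwise we move it on $\Gamma$ with $y'-x'$ fixed. Then $k_\pm$ and $\log|y-x|$ are universally bounded in $C^2$, up to an additive constant. So where $\kappa_\pm\ge c$, the function $\kappa_\pm$ is a supremum of functions with $C^2$ bounds that do not depend on $\delta\ge0$. Hence $v_\pm$ and $v$ are Lipschitz and semiconvex there, with universal constants. Moving $y$ along $\Gamma$ to distance $C\delta$ from $x$ shows that $v$ differs by $O(\delta)$ from its value for $\delta=0$. By semiconvexity, the gradients differ by $O(\sqrt\delta)$ in $L^2$.

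\smallskip
{\it Step 2: the case $\delta=0$.} Let $x$ be a point where $\theta_+>0$ and $\kappa_+$ is twice differentiable. Let $a:=I-\rho_+A\ge0$. We claim that for all tangent vectors $E$
\be\label{br}
\Delta\kappa_++|A|^2\kappa_+\ge4\nabla\kappa_+\cdot E-2\kappa_+\,aE\cdot E .
\ee
It suffices to prove this for a smooth function $\kappa\ge\kappa_+$ which touches $\kappa_+$ at $x$.

Suppose first that the supremum is attained at $y\ne x$. Put $\xi=y-x$ and $Z=2\xi^T/|\xi|^2$, and let $\mathcal R$ be the reflection across $\xi^\perp$. The function
$$\Phi(x,y)=\tfrac12\kappa(x)|y-x|^2-\nu(x)\cdot(y-x)$$
is nonnegative on $\Gamma\times\Sigma_\infty$ near our pair, where it vanishes. There $\nabla_x\Phi=0$, which means $\nabla\kappa=\kappa aZ$, and $\nabla_y\Phi=-\mathcal R\nu$. We apply Lemma \ref{savin} b) to $z\mapsto\Phi(\exp_x(\mathcal R(z-y))^T,z)$. Let $e_i$ be an orthonormal basis of $T_x\Gamma$. When $z$ moves with velocity $\mathcal Re_i$, the point $x$ moves along the geodesic with velocity $e_i$, and $\dot\xi=-Z_i\xi$. Using $H=0$ and $\Delta\nu=-|A|^2\nu$, we find
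$$0\le\Delta\kappa-4\nabla\kappa\cdot Z+2\kappa|Z|^2+|A|^2\kappa-2AZ\cdot Z=\Delta\kappa+|A|^2\kappa-2\kappa\,aZ\cdot Z .$$
This gives \eqref{br}, because $a(Z-E)\cdot(Z-E)\ge0$.

Otherwise $\kappa(x)=A_{11}$, where $e_1$ is a unit eigenvector of $A$. The tensor $\kappa I-A$ is nonnegative near $x$, so $\nabla\kappa=\nabla A_{11}$. The geodesic with velocity $e_1$ has second order contact with the tangent sphere and does not enter it, so $\nabla_1A_{11}=0$. Take a tangent field $V$ with $V=e_1$, $\nabla_1V=E$ and $\nabla_iV=0$ for $i>1$ at $x$. By the Codazzi equations and Simons' identity $\Delta A=-|A|^2A$, the inequality $\Delta(\kappa|V|^2-AV\cdot V)\ge0$ at $x$ is exactly \eqref{br}.

Now $0\le P\le I$, $a\le(1+C\eps)(2-P)$ and $2(2-P)^{-1}-I\ge P^2$. The choice $E=(2-P)^{-1}\nabla v_+$ therefore gives
$$\Delta v_+\ge|P\nabla v_+|^2-|A|^2-C\eps|\nabla v_+|^2 .$$
The same holds for $v_-$. Since $\Delta v=\sum\theta_\pm\Delta v_\pm+D^2/(2\eps)$, it holds for $v$ almost everywhere. By semiconvexity it holds in the sense of distributions.

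\smallskip
{\it Step 3: return to $\Sigma$.} By Steps 1 and 2 we can fix $\delta>0$ so that a) and b) hold, with room to spare, for every limit $\Sigma_\infty$. For this $\delta$ only points with $|y-x|\ge c\delta$ matter. So along the rescaled sequence the functions $k_\pm\varpi$ converge in $C^1$ with respect to $x$. Where $\kappa_\pm\ge c$, it follows that $\kappa_\pm$ converges uniformly, and that every limit of its gradients is the gradient of a function which touches the limit from below. Hence the gradients are eventually bounded by a universal constant, and they converge almost everywhere. The lemma follows by contradiction.
\end{proof}

The number $h=h(\eps)$ will be fixed in the proof of Proposition \ref{reach}. After that, $\delta$ and $L_0$ depend only on $\eps$. On $\Sigma$ we set
$$\rho:=\max\{L_0,e^{-v}\}\ \mbox{ if }\rho_0\ge L_0/4,\qquad\rho:=L_0\ \mbox{ otherwise},$$
and
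$$\kappa:=1/\rho,\qquad r:=(L_0^2+|x|^2)^{1/2}.$$
In integrals with respect to $\mu$, we take $A$, $H$ and all gradients to be zero on $\{\rho=L_0\}$. On $\{\rho>L_0\}$ we have $v=\log\kappa$, $\ell\ge c\rho$ and
\be\label{bds}
|A|+|\nabla v|\le C\kappa,\qquad|H|\le C\kappa^p,\qquad[A]_{C^\alpha(B_{c\rho})}\le C\kappa^{1+\alpha}.
\ee
In particular, $\rho$ is Lipschitz on $\Sigma$ for the Euclidean distance.

The normal segments $x+t\nu(x)$, $|t|\le c\rho(x)$, over $\{\rho>L_0\}$ are disjoint. Hence in any ball $B$ of radius $R$
\be\label{pack}
\int_{B\cap\{L_0<\rho\le R\}}\rho\,d\mu\le CR^7 .
\ee
Let $\mathcal T$ be the union of $\Sigma$ and these segments. The projection $\pi:\mathcal T\to\Sigma$ is Lipschitz. We extend each of the functions $f=\rho,r$ to $\R^n$ by $f(z):=\inf_{y\in\mathcal T}(f(\pi y)+C|z-y|)$. The extensions are Lipschitz and constant on the segments, and they satisfy $c\dist(\cdot,\Sigma)\le\rho\le Cr$ and $r\ge c|z|$.

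\begin{defn}
A positive function $\phi=\Psi(\rho)\eta(r)^2$ is an \emph{admissible weight} if $\Psi$ and $\eta$ are locally Lipschitz, $\Psi$ is bounded, $\eta=O(r^{-4})$, and
$$-3\le\rho\Psi'/\Psi\le\tfrac12,\qquad-6\le r\eta'/\eta\le0 .$$
We put $\mathcal V:=|A|^2+|\nabla v|^2+\kappa^{1+p}+r^{-2}$. We denote by $\mathcal E(\phi)$ any quantity of the form
$$\mathcal E(\phi)=C\sqrt\eps\int\mathcal V\phi\,d\mu+C_\eps\int_{\{\rho\le C_\eps\}}\phi\,d\mu,$$
with constants that do not depend on the weight.
\end{defn}

Admissible weights satisfy $|\nabla\log\phi|\le C\kappa$, and
\be\label{slow}
|x-y|\le\Lambda\rho(x)\quad\Longrightarrow\quad\phi(x)\le C_\Lambda\big(\rho(x)/\rho(y)\big)^{1/2}\phi(y).
\ee

\begin{prop}[Reach inequality]\label{reach}
For every admissible $\phi$,
$$\int\big(\nabla v\cdot\nabla\log\phi+|P\nabla v|^2-\kappa|H|\big)\phi\,d\mu\le\int|A|^2\phi\,d\mu+\mathcal E(\phi).$$
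The same holds with $|A|^2$ replaced by $\frac18|A|^2+C_\eps\rho^2|A|^4$.
\end{prop}

\begin{proof}
We may multiply $\phi$ by a cutoff which vanishes for $\rho\le L$ and equals $1$ for $\rho\ge2L$, with $L=L(\eps)$ as large as we wish. This costs $\mathcal E(\phi)$, and we leave it implicit.

Let $d_*$ be the distance to the set $\{\rho>L_0,\ \rho|A|\ge\eps\}$ in the metric $\kappa|dz|$ of $\R^n$, and let $\chi:=\min\{1,\eps(d_*-1)_+\}^2$. Then $|\nabla\chi|\le C\eps\kappa\sqrt\chi$. We write $\phi=(1-\chi)\phi+\chi\phi$.

\smallskip
{\it Step 1: the curved part.} Cover $\Sigma\cap\{\chi<1,\ \rho\ge L\}$ by balls $B_{c\rho(x_j)}(x_j)$ with bounded overlap. Within distance $1+1/\eps$ of $x_j$, in the metric above, there is a point where $\rho|A|\ge\eps$. By \eqref{bds},
\be\label{curved}
\sum_j\rho(x_j)^{m-2}\phi(x_j)\le C_\eps'\int_{\{\rho|A|\ge\eps/4\}}|A|^2\phi\,d\mu,
\ee
where $C'_\eps$ does not depend on $h$. We choose $h=\eps/C_\eps'$. Lemma \ref{twopoint} and a partition of unity give
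$$\int\nabla v\cdot\nabla((1-\chi)\phi)+|P\nabla v|^2(1-\chi)\phi\le\int|A|^2(1-\chi)\phi+\mathcal E(\phi).$$
By \eqref{curved}, the integral on the right is also at most $C_\eps\int\rho^2|A|^4\phi$. Since $|P\nabla v|\le|\nabla v|$ where $\chi>0$, it remains to prove that
\be\label{flat}
\int\nabla v\cdot\nabla(\chi\phi)+|\nabla v|^2\chi\phi\le\frac18\int|A|^2\chi\phi+\int\kappa|H|\phi+\mathcal E(\phi).
\ee

\smallskip
{\it Step 2: a pointwise inequality in the flat part.} Suppose that $\chi(x)>0$ and $\theta_+(x)>0$; the other side is treated by reversing $\nu$. Then $|A|\le C\eps\kappa$ in $B_{c\rho}(x)$. So the factor $\varpi$ plays no role, and $\kappa_+(x)=k_+(x,y)$ for some $y$ with $c\rho\le|y-x|\le C\rho$. The ball with center $x+\rho_+\nu$ and radius $\rho_+$ misses $\Sigma$ and touches it at $x$ and $y$. By Lemma \ref{savin}, $y\in M$. Let $\nu^*,A^*,H^*$ be the normal, second fundamental form and mean curvature at $y$, with $\nu^*$ pointing into the ball. Then $\rho|A^*|\le C$.

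The function $\kappa_+$ is locally semiconvex. Let $x$ be a point of twice differentiability, and define $a,\xi,Z,\mathcal R$ as in Lemma \ref{twopoint}. The relation $\nabla v_+=aZ$ determines $Z$, and hence $y$, since $2\xi/|\xi|^2=Z+\kappa_+\nu$. So $y=y(x)$ is unique and differentiable at $x$. Differentiating $x+\rho_+\nu=y+\rho_+\nu^*$ gives
$$a^*\,\mathcal RDy=a,\qquad a^*:=\mathcal R(I-\rho_+A^*)\mathcal R\ge0 .$$
We use the inequality $\tr((a^*)^{-1}a)\ge2\tr\sqrt a-\tr a^*$, and the inequality of the means for $\det a^*$. We get
\begin{gather}
\tr(\mathcal RDy)-m\ge\rho_+(H^*-H)-(\tfrac14+C\eps)\rho_+^2|A|^2,\notag\\
|\det Dy|\ge(1-C\eps)(1+\rho_+|H^*|)^{-m}.\label{jac}
\end{gather}
The tangential divergence of $2\xi/|\xi|^2=Z+\kappa_+\nu$ gives
$$\dv Z=\kappa_+H+|Z|^2+\tfrac12(\kappa_+^2+|Z|^2)\big(\tr(\mathcal RDy)-m\big).$$
Since $\rho|A|\le\eps$, we conclude that
\be\label{divZ}
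\dv Z\ge(1-C\eps)|Z|^2-(\tfrac18+C\eps)|A|^2-\tfrac12\kappa|H|-\tfrac12\kappa_+(1+\rho_+^2|Z|^2)(H^*)_- .
\ee
The singular part of $\dv Z=\dv(a^{-1}\nabla v_+)$ is nonnegative. So \eqref{divZ} holds in the sense of distributions.

\smallskip
{\it Step 3: integration.} Let $F:=\theta_+Z_++\theta_-Z_-$, where $Z_\pm$ are the fields of the two sides. Then $|F-\nabla v|\le C\rho|A|(|\nabla v|+D)$, and
$$\dv F\ge\sum\theta_\pm\dv Z_\pm+\frac{D^2}{4\eps}-C\eps|\nabla v|^2 .$$
We test this with $\chi\phi$. By the bound on $\nabla\chi$,
$$|(F-\nabla v)\cdot\nabla(\chi\phi)|\le C\eps(\mathcal V+\chi D^2)\phi .$$
Thus \eqref{flat} follows if we show that the last terms in \eqref{divZ}, from both sides together, contribute at most $\frac12\int\kappa|H|\phi+C\eps\int D^2\chi\phi+\mathcal E(\phi)$.

For this we change variables from $x$ to $y$. Only pairs with $H^*<0$ contribute, and for them $y$ determines the side of $\Sigma$ on which the ball lies. The ball is the largest one tangent at $y$ on that side which misses $\Sigma$, and it touches $\Sigma$ only at $x$ and $y$. So the map $(x,\pm)\mapsto y$ is injective. Also $\rho(y)\le\rho_\pm(x)\le e^{2\eps}\rho(x)$.

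If $\rho(y)<\eps\rho(x)$, then $(\kappa\phi)(x)\le C\sqrt\eps\,(\kappa\phi)(y)$ by \eqref{slow}. In this case $|\det Dy|\ge c$ and $\rho|Z|\le C$. By \eqref{bds}, these points contribute $\mathcal E(\phi)$.

If $\rho(y)\ge\eps\rho(x)$, then $\rho(x)|H^*|\le\eps$ by \eqref{bds}, provided $L$ is large. So the term containing $|Z|^2$ is at most $C\eps|Z|^2$, and $|\det Dy|\ge1-C\eps$ by \eqref{jac}. As $\Psi/\rho$ is decreasing,
$$(\kappa\phi)(x)\le(1+C\eps+C\rho/r)(\kappa\phi)(y).$$
For large $L$ we have $C_\eps\kappa^{p}/r\le\eps(\kappa^{1+p}+r^{-2})$. Hence these points give $\frac12\int\kappa|H|\phi$, up to the allowed errors.
\end{proof}

\section{Stability of $\{u=0\}$}

In this section we turn \eqref{SZ} into an inequality on $\Sigma$. We split the kernel into a near part $K\chi_t$ and a far part $K(1-\chi_t)$, where $t$ may depend on $x$. The bracket in \eqref{SZ} is at least $-\zeta(x)^2\nabla u(x)\cdot\nabla u(y)$. Integrating by parts in $y$, we see that
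\be\label{far}
\mbox{the far part contributes at least }-C\zeta(x)^2|\nabla u(x)|\,t^{-1-p}\mbox{ at each }x .
\ee
The near part produces the second variation of the area.

\begin{lem}\label{near}
Let $x_0\in\Sigma$ and $\ell(x_0)>20R$, with $R\to\infty$.

a) Let $f$ be Lipschitz and constant along the normals in $B_{4R}(x_0)$. Let $0\le\phi\le1$ be supported in $B_R(x_0)$, with $|\nabla\phi|\le C/R$. Then
\begin{multline*}
\iint_{|x-y|\le R}(f(x)-f(y))_+^2|\nabla u(x)||\nabla u(y)|\phi(x)K\\
\le\sigma\int_\Sigma|\nabla f|^2\phi+o(1)\int_{\Sigma\cap B_{4R}(x_0)}|\nabla f|^2 .
\end{multline*}

b) Given $h>0$, if first $S$ and then $R$ are large, then with $x_t=x_0+t\nu(x_0)$,
$$\int_{-S}^S\int_{B_S}\mathcal D(x_t,x_t+z)K(z)\,dzdt\ge(\sigma-h)|A(x_0)|^2-C_SR^{-2p}.$$
\end{lem}

\begin{proof}
a) Write $x=\bar x+t\nu(\bar x)$ and $y=\bar y+\tau\nu(\bar y)$, with $\bar y=\exp_{\bar x}z'$. We apply Jensen's inequality along this geodesic, and use that the geodesic flow preserves the measure $d\bar x\,dz'$. The left side is then at most
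$$\int_{\Sigma\cap B_{4R}(x_0)}\iiint(\nabla f\cdot z')_-^2\;\Xi\;K(z',t-\tau)\,dz'dtd\tau .$$
Here $\Xi\le C(1+|t|)^{-p}(1+|\tau|)^{-p}$, and $\Xi=\phi\,g'(t)g'(\tau)+o(1)$ for bounded $z',t,\tau$. Since $\int|z'|^2K(z',t-\tau)\,dz'=C|t-\tau|^{1-p}$, dominated convergence gives the claim.

b) By \eqref{L1} and \eqref{L2}, the directions of $\nabla u$ at $x_t$ and $x_t+z$ differ by $A(x_0)z^T+o(|A(x_0)|)+O(R^{-p})$. The function $\mathcal D$ is half the square of this difference, times the product of the two lengths. Now integrate over $1/S\le|z|\le S$.
\end{proof}

For $\zeta>0$ define
$$\mathcal G(x):=\int\Big[\mathcal D(x,y)-\Big(1-\frac{\zeta(y)}{\zeta(x)}\Big)_+^2|\nabla u(x)||\nabla u(y)|\Big]K\,dy .$$
Then \eqref{SZ} says that $\int\mathcal G\zeta^2dx\le0$.

\begin{prop}[Stability inequality]\label{stab}
Let $p_0:=p-\frac16$. Let $\phi$ and $\zeta^2$ be admissible, where $\zeta=\psi(\rho)\eta(r)$ with $\psi$ nonincreasing. Then
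$$\int\big(|A|^2+p_0\kappa|H|+c\kappa^{1+p}-|\nabla\log\zeta|^2\big)\phi\,d\mu\le\frac1\sigma\int\mathcal G\phi\,dx+\mathcal E(\phi).$$
\end{prop}

\begin{proof}
{\it Step 1: reduction to the far part.} Since $\mathcal G$ is bounded, the region $\{\rho\le L\}$ contributes $\mathcal E(\phi)$, for any $L=L(\eps)$. Elsewhere we split the kernel at $t=c_1\rho(x)$, with $c_1$ small.

If $\dist(x,\Sigma)\ge4c_1\rho(x)$, then $\mathcal G(x)\ge-C\rho^{-1-2p}$, by Lemma \ref{decay} and \eqref{far}. For such $x$ we have $\mu(B_{C\rho(x)}(x))\ge c\rho(x)^m$. By Fubini's theorem and \eqref{slow}, these points cost at most $C\int\kappa^{2p}\phi\,d\mu\le\mathcal E(\phi)$.

The remaining points lie in $\mathcal T$. For the near part we use $(1-\zeta(y)/\zeta(x))_+\le(\log\zeta(x)-\log\zeta(y))_+$, Lemma \ref{near} and a partition of unity. This gives at least $\sigma\int(|A|^2-|\nabla\log\zeta|^2)\phi\,d\mu-\mathcal E(\phi)$.

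The far part of $\mathcal G$ is $|\nabla u(x)|\mathcal F(x)$, where
$$\mathcal F(x):=\int\Big(\varsigma(y)|\nabla u(y)|-\frac{\nabla u(x)}{|\nabla u(x)|}\cdot\nabla u(y)\Big)(1-\chi_t(x-y))K\,dy,$$
and $\varsigma(y):=1-(1-\zeta(y)/\zeta(x))_+^2\in[0,1]$. By \eqref{far}, $\mathcal F\ge-C\kappa^{1+p}$. So we may discard the points at distance more than $S=S(\eps)$ from $\Sigma$. On what is left of each normal segment, the integral of $|\nabla u|$ is $2+O(\eps)$. It therefore suffices to prove that
\be\label{goal}
2\mathcal F\ge\sigma\big(p_0\kappa|H|+c\kappa^{1+p}\big)-C\sqrt\eps\,\kappa^{1+p}
\ee
on these segments, except over a subset of $\Sigma$ on which $\int\kappa^{1+p}\phi\,d\mu\le\mathcal E(\phi)$.

\smallskip
{\it Step 2: the exceptional set.} Call $x\in\Sigma\cap\{\rho>L_0\}$ exceptional if
$$\int_{B_{\rho(x)/\eps}(x)}\min\{1,\rho(y)/\rho(x)\}^2\,\mathcal V(y)\,d\mu(y)>\Lambda\rho(x)^{m-1-p}.$$
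We use Fubini's theorem, \eqref{pack} and \eqref{slow}, and sum over the dyadic values of $\rho(x)$. We find that the integral of $\kappa^{1+p}\phi$ over the exceptional set is at most $C_\eps\Lambda^{-1}\int\mathcal V\phi\,d\mu$. We fix $\Lambda=C_\eps/\eps$.

\smallskip
{\it Step 3: the limit configuration.} It remains to check \eqref{goal} along a sequence of nonexceptional points with $\rho\to\infty$. Rescale so that the point is $0$, $\nu(0)=e_n$ and $\rho(0)=1$. Let $\Sigma_\infty$ and $u_\infty$ be the limits of $\Sigma$ and $u$. In the new variables, in $B_{1/\eps}$,
$$\int\min\{1,\rho\}^2\big(|A|^2+|\nabla v|^2+r^{-2}\big)d\mu\to0,\qquad\mu(\{\rho\le\lambda\})\le\Lambda\lambda^{p-1}\quad(\lambda\le1).$$
So $\eta/\eta(0)\to1$. Moreover, a sheet through a point where $\rho$ stays away from $0$ converges to a hyperplane across $B_{1/\eps}$, on which the limit of $\rho$ is constant. The sheet through $0$ converges to $\{z_n=0\}$, with $\rho=1$. Hence in $B_{1/\eps-3}$ the region $\{0<|z_n|<2\}$ misses $\Sigma_\infty$, and $u_\infty=\sgn z_n$ there.

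Since $\max\kappa_\pm(0)\ge e^{-\eps}$, the set $\Sigma_\infty$ has a point within $C\sqrt\eps$ of $2e_n$ or of $-2e_n$. By the lower bound for $\mu$ in Lemma \ref{vol}, there are points within $\sqrt\eps$ of it where $\rho$ stays away from $0$. So a second sheet converges to a hyperplane. This hyperplane misses the region above, so it is $C\sqrt\eps$-close to $\{z_n=\pm2\}$. It faces the first sheet, so $\rho\le1+C\sqrt\eps$ on it. As $\psi$ is nonincreasing, $\varsigma\ge1-C\sqrt\eps$ on the second sheet, while $\varsigma\to1$ on the first.

Let $F_0:=\int_{\{z_n>2\}}K$, so that $\int_{\{z_n=2\}}K=\int_{\{z_n>2\}}|\p_nK|=pF_0/2$. With $f:=\frac12|u_\infty-\sgn z_n|\in[0,1]$, put
$$t_\pm:=\frac1{F_0}\int_{\{\pm z_n>2\}}fK,\qquad s_\pm:=\frac2{pF_0}\int_{\{\pm z_n>2\}}f|\p_nK| .$$
In $\mathcal F$, the contribution of the first sheet to the first term cancels that of $\sgn z_n$ to the second. The second sheet contributes at least $pF_0-C\sqrt\eps$ to the first term. We integrate by parts what is left of the second term, and we use \eqref{L3}. In the original variables we obtain
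\be\label{FH}
\begin{aligned}
\liminf\rho^{1+p}\mathcal F&\ge pF_0(1+s_++s_-)-C\sqrt\eps,\\
\lim\sigma\rho^p|H|&\le4F_0\max t_\pm+C\eps .
\end{aligned}
\ee

\smallskip
{\it Step 4: comparison of $t_\pm$ and $s_\pm$.} For the probability measure $K\,dz/F_0$ on $\{z_n>2\}$, the function $2|\p_nK|/(pK)=2(n+p)z_n/(p|z|^2)$ has mean $1$. The variables $z_n$ and $z_n^2/|z|^2$ are independent. The first has density proportional to $z_n^{-1-p}$, and the second has the beta distribution with parameters $\frac{1+p}2,\frac m2$. So the variance of this function is
$$V=\frac{n+p}{n+p+2}\cdot\frac{(1+p)(3+p)}{p(p+2)}-1,\qquad\mbox{and}\qquad pV\le\frac9{11}\Big(p+\frac74\Big)-p\le\frac54 .$$
By the Cauchy--Schwarz inequality,
$$s_\pm\ge t_\pm-\sqrt{Vt_\pm(1-t_\pm)}\ge2t_\pm-1-Vt_\pm/4 .$$
Thus $p(1+s_\pm)\ge2(p-\frac5{32})t_\pm$. Since $\frac5{32}<\frac16$, we get $p(1+s_++s_-)\ge2p_0\max t_\pm+c$. Together with \eqref{FH}, this proves \eqref{goal}.
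\end{proof}

Next we transfer to $\Sigma$ the inequality of Schoen, Simon and Yau \cite{SSY}. It states that
\be\label{ssy}
\int|A|^4\varphi^2\le C\int|A|^2|\nabla\varphi|^2
\ee
for compactly supported Lipschitz $\varphi$ on a two-sided stable minimal hypersurface.

\begin{lem}\label{four}
For every $h>0$ there is $C_*=C_*(h,\eps)$ such that, whenever $\eta(r)^2$ is admissible,
$$\int|A|^4\eta^2d\mu\le C\int|A|^2(r^{-2}+h\kappa^2)\eta^2d\mu+C_*\int_{\{\rho\le C_*\}}\eta^2d\mu .$$
\end{lem}

\begin{proof}
A \emph{patch} of size $t$ is a set $\Sigma\cap\{t/\Lambda\le\rho\le\Lambda t\}\cap B_{\Lambda t}(x)$. Its double is obtained by replacing $\Lambda$ with $2\Lambda$. For some $\Lambda=\Lambda(h)$ there is a partition $\sum\varphi_j^2=1$ with $\sum|\nabla\varphi_j|^2\le h\kappa^2$, where the $\varphi_j$ are supported in patches whose doubles have overlap at most $C_h$. To build it, first cut the range of $\log\rho$ into intervals of length $Ch^{-1/2}$. Then cut each resulting region by cubes whose side is $Ch^{-1/2}$ times the largest value of $\rho$ in it.

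As $t\to\infty$, the rescaled doubles converge in $C^2$, with multiplicity one, to a minimal hypersurface. This hypersurface is stable. Indeed, transplant a nonnegative test function to $\Sigma$, extend it to be constant along the normals, cut it off at distance $ct/\Lambda$, and insert it in \eqref{SZ}. By \eqref{far} and Lemma \ref{decay}, the far part and the cutoff cost $O(t^{m-1-p})=o(t^{m-2})$. By Lemma \ref{near}, the rest gives the stability inequality.

Now \eqref{ssy} involves no derivative of $A$. So for any $h'>0$ and all patches of sufficiently large size $t_j$,
$$\int|A|^4\eta^2\varphi_j^2\le C\int|A|^2|\nabla(\eta\varphi_j)|^2+h't_j^{m-4}\sup_{\operatorname{supp}\varphi_j}\eta^2 .$$
If $\rho^2|A|^2\ge h$ somewhere in the patch, then by \eqref{bds} the last term is at most $C_hh'\int|A|^2\kappa^2\eta^2$, with the integral taken over the double. Otherwise we simply use $|A|^4\le h|A|^2\kappa^2$ in the patch. We choose $h'$ small and sum over $j$.
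\end{proof}

\section{Classification of stable solutions}

We add $\tau$ times the inequality of Proposition \ref{reach} to that of Proposition \ref{stab}. For $0<\tau\le p_0$ the terms with $\kappa|H|$ can be dropped, and
\begin{multline}\label{sum}
\int\Big[(1-\tau)|A|^2+c\kappa^{1+p}+\tau|P\nabla v|^2+\tau\nabla v\cdot\nabla\log\phi-|\nabla\log\zeta|^2\Big]\phi\,d\mu\\\le\frac1\sigma\int\mathcal G\phi\,dx+\mathcal E(\phi).
\end{multline}
Here the term $(1-\tau)|A|^2$ may be replaced by $-C_\eps\rho^2|A|^4$.

Take first $\tau=\frac34$. Suppose that $\nabla\log\zeta=q\nabla v+O(1/r)$ with $0\le q\le\frac32$, and that $|\nabla\log(\phi/\zeta^2)|\le c_2|\nabla v|$ with $c_2$ small. Then $2\tau q-q^2\ge0$. Also $|\nabla v|\le|P\nabla v|+C|A|$ by \eqref{bds}. So for small $\eps$ there is $L=L(\eps)$ such that
\be\label{coer}
c\int\mathcal V\phi\,d\mu\le C\int r^{-2}\phi\,d\mu+\frac1\sigma\int\mathcal G\phi\,dx+L\int_{\{\rho\le L\}}\phi\,d\mu .
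\ee

The next lemma controls the part of $\Sigma$ where we have no regularity.

\begin{lem}\label{moment}
If $\eps$ is small and $\eta(r)^2$ is admissible, then
$$\int\kappa^{\frac72+p}\eta^2d\mu\le C_\eps\int\kappa^{\frac52}r^{-2}\eta^2d\mu .$$
\end{lem}

\begin{proof}
For constants $L\ll L_1\ll L_2$ we apply \eqref{coer} with
$$\zeta=\max\{\rho,L_2\}^{-5/4}\eta,\qquad\phi=\vartheta\zeta^2,\qquad\vartheta=\min\{1,\rho/L_1\}^{c_2}.$$
By \eqref{SZ}, $\int\mathcal G\phi\le-\int\mathcal G(1-\vartheta)\zeta^2$.

If $\rho(x)<L_1$, then the first factor of $\zeta$ is constant in $B_{2t}(x)$, where $t=cL_2$. So by \eqref{far},
$$\mathcal G(x)\ge\int_{B_t(x)}\mathcal DK\,dy-CL_2^{-1-p}-C(L_2)r^{-2}.$$
By Lemma \ref{defect} a), there are $t_L$ and $c_L>0$ such that $\mathcal Q(x,t_L)\ge c_L$ at all points of $\Sigma\cap\{\rho\le L\}$. If $L_1$ is large, then $\vartheta\le\frac12$ within distance $t_L$ of these points. Hence, with $c_L'>0$ independent of $L_1$ and $L_2$,
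$$\frac1\sigma\int\mathcal G\phi\le-c_L'\int_{\{\rho\le L\}}\zeta^2d\mu+\int_{\{\rho\le CL_1\}}\big(C(L_1)L_2^{-1-p}+C(L_2)r^{-2}\big)\zeta^2d\mu .$$
We choose $L_1$ so large that $L\vartheta\le c_L'$ on $\{\rho\le L\}$. This removes the last term of \eqref{coer}. Then we choose $L_2$ so large that the term with $L_2^{-1-p}$ is absorbed by $c\int\kappa^{1+p}\phi\,d\mu$. Finally, $\phi$ is comparable to $\kappa^{5/2}\eta^2$.
\end{proof}

Let $\beta:=2/(1+p)$. By Lemma \ref{moment}, the set $\{\kappa\ge C_\eps r^{-\beta}\}$ carries at most half of the integral on its right side, if the constant is large enough. Therefore
\be\label{mom2}
\int\big(\kappa^{\frac72+p}+\kappa^{\frac52}r^{-2}\big)\eta^2d\mu\le C_\eps\int_{\{\kappa\le C_\eps r^{-\beta}\}}\kappa^{\frac52}r^{-2}\eta^2d\mu .
\ee

\begin{proof}[Proof of Theorem \ref{TM}]
We derive a contradiction from the existence of $u$.

\smallskip
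{\it Step 1: the critical exponent.} Let
$$b:=\inf\Big\{b':\int\kappa^2r^{-2-2b'}d\mu<\infty\Big\}.$$
This number does not depend on $\eps$, since $\rho$ is comparable to $1+\rho_0$. We claim that
\be\label{b}
1\le b\le\frac{5-3\beta}2 .
\ee
The lower bound follows from $\kappa\ge c/r$ and $\mu(B_R)\ge cR^6$. For the upper bound, take $b'$ slightly larger than $(5-3\beta)/2$. By monotone convergence, \eqref{mom2} holds for $\eta^2=r^{-2b'+\beta/2}$. Since $\kappa^2\le\kappa^{5/2}r^{\beta/2}+\rho r^{-3\beta}$, we get
$$\int\kappa^2r^{-2-2b'}d\mu\le C_\eps\int\rho\,r^{-2-2b'-3\beta}d\mu,$$
which is finite by \eqref{pack}.

\smallskip
{\it Step 2: the test function.} If $b>1$, we assume that $\eps<b-1$. Let
$$\eta=r^{-b+\eps}\min\{1,R/r\}^{2\eps}\min\{1,R'/r\}^3,\qquad\zeta=\kappa\eta,\qquad\phi=\zeta^2,$$
and define
$$I:=\int r^{-2}\phi\,d\mu,\qquad\langle f\rangle:=\frac1I\int f\,r^{-2}\phi\,d\mu .$$
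Given $R$, we choose $R'>R$ so large that $\{r>R'\}$ contributes at most $1$ to $I$. By the definition of $b$, $I\to\infty$ as $R\to\infty$. Below, $o(1)$ denotes a quantity that tends to $0$ when first $R\to\infty$ and then $\eps\to0$.

Bounded sets carry a vanishing fraction of $I$, and the right side of \eqref{mom2} is at most $C_\eps I\langle r^{-\beta/2}\rangle$. So for each fixed $\eps$ and $L'$,
\be\label{negl}
\frac1I\int_{\{\rho\le L'\}}\eta^2d\mu\to0\qquad\mbox{as }R\to\infty .
\ee
Since $\int\mathcal G\phi\le0$, inequality \eqref{coer} now gives
\be\label{VI}
\int\mathcal V\phi\,d\mu\le CI\ \mbox{ for large }R,\qquad\mathcal E(\phi)=o(1)I .
\ee

Put $X:=r\nabla v$ and $Y:=\nabla r=x^T/r$. Then $\langle|X|^2\rangle\le C$ and $|Y|\le1$, and $r\nabla\log\zeta=X-bY+O(\eps)$ on $\{r<R'\}$. We apply the divergence theorem on $\Sigma$ to $\phi x/r^2$, cut off where $\rho$ is bounded. For large $\rho$ we have $|H|/r\le C\kappa^p/r\le\eps\mathcal V$, so
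\be\label{rad}
\Big|\int\big(6-2|Y|^2+rY\cdot\nabla\log\phi\big)r^{-2}\phi\,d\mu\Big|\le\mathcal E(\phi).
\ee
This holds for any admissible weight. For our $\phi$ it gives
\be\label{z}
z:=-\langle X\cdot Y\rangle=3-(1+b)\langle|Y|^2\rangle+o(1)\ge2-b+o(1).
\ee

\smallskip
{\it Step 3: two negligible terms.} We claim that
\be\label{AY}
\langle|\rho AY|^2\rangle=o(1),
\ee
and that, if $b>1$, then for fixed $\eps$
\be\label{A4}
\frac1I\int\rho^2|A|^4\phi\,d\mu\to0\qquad\mbox{as }R\to\infty .
\ee
Let $\lambda>0$ be small. By \eqref{VI}, the set $\{\rho\le\lambda r\}$ contributes at most $C\lambda^2$ to $\langle\rho^2|A|^2\rangle$.

Suppose that $b>1$. By \eqref{pack}, the set $\{\rho\ge\lambda r\}\cap\{t\le r\le2t\}$ has measure $O(t^6)$. Since $b-\eps>1$, the contribution of $\{\rho\ge\lambda r\}$ to $I$ stays bounded as $R\to\infty$. Hence $\langle\rho^2|A|^2\rangle\to0$, which gives \eqref{AY}. Lemma \ref{four}, with \eqref{negl} and \eqref{VI}, then gives \eqref{A4}.

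Suppose that $b=1$. We apply \eqref{rad} to the weight $r^{-2}\eta^2\le C\phi$, and obtain
$$\int_{\{\rho>L_0\}}\frac{(x\cdot\nu)^2}{r^2}\,r^{-4}\eta^2d\mu\le\int(1-|Y|^2)r^{-4}\eta^2d\mu=o(1)I .$$
Cover the far part of $\{\rho\ge\lambda r\}$ by balls of radius $c\lambda r$ with bounded overlap. We have $\nabla(x\cdot\nu)=-rAY$. By \eqref{bds} and interpolation, in each of these balls, for any $h>0$,
$$\int|rAY|^2d\mu\le\int\big(h+C(h,\lambda)(x\cdot\nu)^2r^{-2}\big)d\mu .$$
So $\{\rho\ge\lambda r\}$ contributes at most $Ch+o(1)$ to
$$\langle|\rho AY|^2\rangle=\frac1I\int|rAY|^2r^{-4}\eta^2d\mu .$$
This proves \eqref{AY}.

\smallskip
{\it Step 4: the contradiction.} By \eqref{AY}, $\langle PX\cdot Y\rangle=-z+o(1)$. So both $\langle|PX|^2\rangle$ and $\langle|X|^2\rangle$ are at least $z^2+o(1)$.

If $b=1$ we use \eqref{sum} with $\tau=\frac56$. If $b>1$ we use its second form with $\tau=p_0$, together with \eqref{A4}. In both cases
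\begin{align*}
o(1)&\ge\big\langle\tau|PX|^2+2\tau X\cdot(X-bY)-|X-bY|^2\big\rangle\\
&\ge(3\tau-1)z^2+2b(\tau-1)z-b^2+o(1)\\
&=(z+b)^2\big(\tau w(w+2)-1\big)+o(1),\qquad w:=\frac z{z+b}.
\end{align*}
By \eqref{z}, $z+b\ge2+o(1)$ and $w\ge w_0+o(1)$, where $w_0:=1-b/2>0$. Therefore
\be\label{last}
\tau w_0(w_0+2)\le1 .
\ee
If $b=1$, the left side equals $\frac{25}{24}$, so \eqref{last} is false. If $b>1$, then \eqref{b} gives $w_0\ge\frac{5-p}{4(1+p)}$, and \eqref{last} implies
$$(p-\tfrac16)(5-p)(13+7p)-16(1+p)^2\le0 .$$
This cubic has second derivative $\frac{43}3-42p$, so it is concave on $[1,2]$. It equals $\frac83$ at $p=1$ and $\frac92$ at $p=2$. Hence it is positive on $[1,2]$, and we have a contradiction in this case too.
\end{proof}

The passage from stable to monotone solutions is standard; compare \cite{CC}, \cite{CFFFS}, \cite{O}.

\begin{proof}[Proof of Theorem \ref{T8}]
The function $\p_nu$ is a positive solution of the linearized equation, so $u$ is stable. Its limits $u^\pm$ as $x_n\to\pm\infty$ are stable solutions in $\R^{n-1}$, with $W$ multiplied by a constant. By Theorem \ref{TM} they are one-dimensional.

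We show that $u$ is a global minimizer. Let $\tilde u$ minimize $J$ in a ball $B$, with $\tilde u=u$ outside $B$. Then $\tilde u$ is continuous and $|\tilde u|<1$. If $u^+$ or $u^-$ is not constant, we slide its translates against $\tilde u$. In all cases we find $u^-<\tilde u<u^+$ in $\overline B$. Hence $u(\cdot-te_n)<\tilde u<u(\cdot+te_n)$ for large $t$. By the strong maximum principle we can decrease $t$ to $0$, so $\tilde u=u$.

By \cite{SV1}, \cite{SV2}, a sequence of blow-downs of $\{u>0\}$ converges to a set $E$ of minimal perimeter, and the zero sets converge locally uniformly to $\p E$. The set $E$ is monotone in the direction $e_n$, and so is its tangent cone at infinity. As $n\le8$, this cone is smooth away from its vertex, and $\nu\cdot e_n\ge0$ is a Jacobi field of degree zero on it. Integrating its equation over the link shows that the cone is either flat or invariant in the direction $e_n$. In the second case the vertex is not an isolated singularity, so the cone is flat again. Thus $E$ is a half-space, and $\{u=0\}$ is asymptotically flat. By \cite[Theorem 1.1]{S2}, $u$ is one-dimensional.
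\end{proof}

\end{document}
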